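\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{question}{The Shortlex Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Prob{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\e{\varepsilon}
\newcommand{\grate}{\mathbf{h}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
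\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title{A biautomatic group with no geodesic automatic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An automatic group can fail to be shortlex automatic over a particular generating set. We show that it can fail over all of them. Our example is a congruence subgroup of a quaternion lattice acting on a product of two trees. It is biautomatic and has finite index in a shortlex automatic group, but no finite symmetric generating set supports an automatic structure made of geodesics.

The proof counts the loops of a word acceptor, which are shortest representatives of conjugacy classes, and compares their lengths with translation lengths in the trees.
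\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$. An \emph{automatic structure} over $S$ is a regular language $\cL\subseteq S^*$ mapping onto $G$, in which words that end at distance at most one apart stay uniformly close at all times. It is \emph{geodesic} if all its words are geodesic. The group is \emph{shortlex automatic} over $S$ if, for some ordering of $S$, the lexicographically least geodesics form an automatic structure. Shortlex structures are the ones usually sought by computer, and any geodesic automatic structure gives a rational growth series.

Hyperbolic groups are shortlex automatic over every generating set \cite{ECHLPT}. Coxeter groups \cite{BH}, right-angled Artin groups \cite{HM} and Artin groups of large type \cite{HR} are shortlex automatic over their standard generators. In general the generating set matters. There are virtually abelian counterexamples in \cite[Sections 3.5 and 4.4]{ECHLPT}, and Neumann and Shapiro \cite{NS97} found a virtually abelian group with a generating set over which no regular language of geodesics maps onto the group. These failures can be repaired by changing generators: virtually abelian groups, geometrically finite hyperbolic groups, and more generally groups hyperbolic relative to virtually abelian subgroups have geodesic automatic structures over suitable generating sets \cite{NS95,AC16}. This leaves the following question, which to our knowledge has been open since the examples of \cite{ECHLPT}.

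\begin{question}
Is every automatic group shortlex automatic over some finite generating set? Does it at least have a geodesic automatic structure over some finite generating set?
\end{question}

We answer both parts in the negative. Let $\Lambda$ be the group formed by the classes, modulo rational scalars, of the integer quaternions $x_0+x_1\qi+x_2\qj+x_3\qk$ with $x_0$ odd, $x_1,x_2,x_3$ even, and norm of the form $5^a13^b$. Let $\Gamma$ consist of the classes for which $a,b$ are even and $x_1,x_2,x_3$ are divisible by $9$. This is a normal subgroup of finite index.

\begin{theorem}\label{thm:main}
The group $\Gamma$ acts freely and cocompactly on a product of two trees and is biautomatic. It has no geodesic automatic structure over any finite symmetric generating set. In particular, it is not shortlex automatic over any such set.
\end{theorem}

Since $\Lambda$ is shortlex automatic, we also obtain

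\begin{corollary}\label{cor:index}
Neither being shortlex automatic over some generating set, nor having a geodesic automatic structure over some generating set, passes to subgroups of finite index.
\end{corollary}

Our argument loosely resembles the proof by Antol\'in and Ciobanu \cite{AC17} that, whatever the generating set, a language of shortest conjugacy representatives in a non-elementary hyperbolic group is not regular. They confront what an automaton can count with a geometric count that has the same form for all generating sets. The latter comes from the principle that, in negative curvature, conjugation amounts to cyclic permutation. We count the loops of a word acceptor, which are shortest conjugacy representatives because all their powers are geodesic. In a product of trees an axis can be slid along itself, which is cyclic permutation, and also sideways across a flat. Averaging over both motions gives a count, Proposition \ref{prop:count}, that holds for every generating set and restricts the possible loops.

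The argument is organized around one inequality. Let $\ell(g)\in\Z^2$ be the pair of translation lengths of $g$ in the two trees, and let $\rho=(\log 5,\log 13)$. Given a finite symmetric generating set $S$ of $\Gamma$, let $|g|_S$ be word length and let $\grate=\lim\frac1n\log\#\{g : |g|_S\le n\}$.

\begin{theorem}\label{thm:rigid}
If $\Gamma$ has a geodesic automatic structure over $S$, then
\begin{equation}\label{eq:main}
\rho\cdot\ell(g)\le \grate\,|g|_S\qquad\text{for all }g\in\Gamma .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:obstruct}
If a regular language of geodesics over $S$ maps bijectively onto $\Gamma$, then \eqref{eq:main} fails.
\end{theorem}

Theorem \ref{thm:rigid} has two main ingredients. One is the measure rigidity theorem of Einsiedler and Lindenstrauss \cite{EL}, from which we derive the count. The other is a degree argument, which shows that normal forms sweep out every flat. We also borrow two devices from first-passage percolation: bounding upper tails by means of parallel paths \cite{Kesten}, and stationary limits of distance functions \cite{DH}. Theorem \ref{thm:obstruct} is elementary.

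Lattices in products were used by Leary and Minasyan \cite{LM} and by Hughes and Valiunas \cite{HV} to obstruct biautomaticity, in the second case through a rigidity property of translation lengths. Their obstructions cannot apply to $\Gamma$, which is biautomatic.

\section{The lattice and the proof of Theorem \ref{thm:main}}\label{sec:lattice}

The Hamilton quaternions split over $\Q_5$ and $\Q_{13}$, so $\Lambda$ embeds in
\[G=\PGL_2(\Q_5)\times\PGL_2(\Q_{13}).\]
Let $T_1,T_2$ be the Bruhat--Tits trees, of degrees $6$ and $14$, with their standard base vertices $o_1,o_2$. By \cite{Mozes} (see also \cite{BM}), $\Lambda$ is a torsion-free arithmetic lattice in $G$ that acts simply transitively on the vertices of $Y=T_1\times T_2$. We identify $\Lambda$ with this vertex set. Elements of $\Gamma$ move vertices of each tree an even distance, so they invert no edges.

Let $d(g)=(d_1(g),d_2(g))$, where $d_i(g)$ is the distance from $o_i$ to $go_i$. Inequalities between vectors, strict or not, are meant in each coordinate. We write $\|z\|=|z_1|+|z_2|$ and $\dist(x,y)=\|d(x^{-1}y)\|$. The function $d$ is subadditive, and $\ell(g)=\lim d(g^n)/n\le d(g)$. If $g$ is represented by an integer quaternion $x$ divisible by neither $5$ nor $13$, then $\Nm x=5^{d_1(g)}13^{d_2(g)}$. For any representative $x$,
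\begin{equation}\label{eq:translation}
\ell_1(g)=\max\{0,\ \ord_5\Nm x-2\ord_5\re x\},
\end{equation}
and likewise for $\ell_2$ and $13$. The \emph{weight} of $g$ is $\omega(g)=e^{-\rho\cdot d(g)}$. The number of elements with $d(g)=z$ lies between $e^{\rho\cdot z}$ and $2e^{\rho\cdot z}$.

A product $g_1\cdots g_k$ is \emph{reduced} if $d(g_1\cdots g_k)=\sum d(g_j)$. For $0\le z\le d(g)$ there is a unique reduced factorization $g=g'g''$ with $d(g')=z$.

\begin{lemma}\label{lem:connect}
\begin{enumerate}
\item[{\rm (a)}] For all $g,g'\in\Lambda$ there is $c$ with $d(c)=(1,1)$ such that $gcg'$ is reduced.
\item[{\rm (b)}] There is a finite set $F\subseteq\Gamma$ such that every $g\in\Gamma$ satisfies $\ell(gf)\ge d(g)$ for some $f\in F$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $84$ elements $c$ with $d(c)=(1,1)$. Prescribing $co_1$ or $c^{-1}o_1$ leaves $14$ of them, and prescribing $co_2$ or $c^{-1}o_2$ leaves $6$. As $4\cdot14+4\cdot6<84$, we can make each of these four vertices avoid two given values. This gives (a).

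For (b), fix $u\in\Gamma$ with $d(u)>0$. Choose $c$ so that $co_i\notin[o_i,g^{\pm1}o_i]$ and $c^{-1}o_i\notin[o_i,u^{\pm1}o_i]$, and put $f=cuc^{-1}$. If $d_i(g)>0$, the powers of $gcuc^{-1}$ do not backtrack in $T_i$, so $\ell_i(gf)\ge d_i(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:index}]
A group acting freely and cocompactly on a CAT(0) cube complex is biautomatic \cite{NR}. Every automatic structure contains one that maps bijectively onto the group \cite[Theorem 2.5.1]{ECHLPT}. A geodesic automatic structure on $\Gamma$ would therefore make Theorems \ref{thm:rigid} and \ref{thm:obstruct} contradict each other.

Generate $\Lambda$ by its elements of norms $5$ and $13$, ordering those of norm $5$ first. The Cayley graph is the $1$-skeleton of $Y$. A shortlex word is a freely reduced word in the generators of norm $5$ followed by a freely reduced word in those of norm $13$. This language is regular. Its paths move first in $T_1$ and then in $T_2$, so they fellow travel.
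\end{proof}

\begin{notation}\label{not:automaton}
Suppose that a regular language of geodesics $\cL$ maps bijectively onto $\Gamma$. We fix a deterministic automaton for $\cL$ in which every state lies on an accepted path. Labels of paths are then geodesic. Two paths with the same initial and terminal states are equal if they represent the same element. We write $M_\sigma$ for the monoid of \emph{loops} at a state $\sigma$, that is, labels of closed paths at $\sigma$. The length of a word $w$ is $|w|$, and its prefix of length $t$ is $w_t$.
\end{notation}

\section{Permute and slide: a count for every generating set}\label{sec:count}

In this section $S$ is any finite symmetric generating set of $\Gamma$. Fix a $\Gamma$-equivariant retraction $x\mapsto\bar x$ of $\Lambda$ onto $\Gamma$, and put $D(x,y)=|\bar x^{-1}\bar y|_S$. Let $K\ge1$ be any constant such that
\[D(x,y)\le K\dist(x,y),\qquad \dist(x,\bar x)\le K,\qquad \|d(s)\|\le K\quad(s\in S),\]
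and let $\delta=1/K$.

A \emph{flat} is a map $A\colon\Z^2\to\Lambda$ that is a product of parametrized geodesic lines in $T_1$ and $T_2$. Let $\Omega$ be the compact space of flats modulo $\Gamma$. The group $\Z^2$ acts on it by the shifts $\theta^z$. The group $G$ acts transitively on flats, so $\Omega$ is the quotient of $\Gamma\backslash G$ by the maximal compact subgroup of the diagonal group, and the shifts are induced by the diagonal group. Let $m$ be the image of Haar probability measure. Under $m$ the coset $\Gamma A(0)$ is uniform, and the two lines through $A(0)$ are independent and uniform.

\begin{lemma}\label{lem:ergodic}
The measure $m$ is $\Z^2$-ergodic. It has finitely many ergodic components under each of $\theta^{(1,0)}$ and $\theta^{(0,1)}$.
\end{lemma}
\begin{proof}
By Mautner's lemma, a function in $L^2(\Gamma\backslash G)$ that is invariant under the diagonal group of one factor is invariant under that whole factor. This gives the first claim. By strong approximation, the closure of the product of $\Gamma$ with either factor contains $\PSL_2(\Q_5)\times\PSL_2(\Q_{13})$, which has finite index in $G$. This gives the second.
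\end{proof}

We use the following case of the main theorem of \cite{EL}, which extends work of Lindenstrauss \cite{Lin}.

\begin{theorem}[Einsiedler--Lindenstrauss]\label{thm:EL}
An ergodic $\Z^2$-invariant probability measure on $\Omega$ either equals $m$ or has zero entropy for every $\theta^z$.
\end{theorem}

To match this with \cite{EL}, lift the measure to an ergodic measure for the diagonal group on $\Gamma\backslash G$. The underlying $\Q$-group is absolutely simple, and $G$ has rank two. Its proper reductive $\Q$-subgroups are virtually tori, and their orbits carry no entropy. So a measure of positive entropy is invariant under a subgroup of finite index in $G$. Such a subgroup generates $G$ together with the diagonal group.

Write $D_A(z,z')=D(A(z),A(z'))$. The function $z\mapsto\int D_A(0,z)\,dm$ is subadditive and is unchanged by changing the signs of the coordinates. Hence
\[\mu(z)=\lim_{n\to\infty}\frac1n\int D_A(0,nz)\,dm\ \le\ \int D_A(0,z)\,dm\]
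extends to a seminorm on $\R^2$, which is non-decreasing in each coordinate on the positive quadrant.

\begin{proposition}\label{prop:count}
We have $(D_A(0,z)-\mu(z))/\|z\|\to0$ in $L^1(m)$ as $\|z\|\to\infty$, and
\begin{equation}\label{eq:count}
\sum_{g\in\Gamma,\ \|d(g)\|\le n}\omega(g)\,e^{\delta(|g|_S-\mu(d(g)))}\le e^{o(n)}.
\end{equation}
\end{proposition}
\begin{proof}
Fix an integer vector $u>0$ and $a>0$, and let
\[E_n=\{A : D_A(0,nu)\ge n(\mu(u)+a)\}.\]
Suppose that $\frac1n\log m(E_n)\to-\eta>-\infty$ along a subsequence. We claim that $\eta\ge\delta a$.

Partition $\Omega$ according to the restriction of $A$ to the rectangle $[0,u]$. This clopen partition generates the topology under $\theta^u$. The join of its first $n$ translates is the partition by restrictions to $[0,nu]$, whose atoms all have the same measure $e^{-n\rho\cdot u+O(1)}$. Let $\nu_0$ be a limit point of the measures $\frac1n\sum_{j<n}\theta^{ju}_*m(\,\cdot\mid E_n)$. By Misiurewicz's argument \cite[proof of Theorem 8.6]{Walters}, the entropy of $\theta^u$ for $\nu_0$ is at least $\rho\cdot u-\eta$.

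For fixed $z\in\Z^2$ and $r\ge1$, travelling along a parallel line gives
\[D_A(0,nu)\le\frac1r\sum_{j<n}D_A\big(z+ju,\,z+(j+r)u\big)+O(1).\]
So every translate $\nu=\theta^z_*\nu_0$ satisfies
\begin{equation}\label{eq:slow}
\frac1r\int D_A(0,ru)\,d\nu\ge\mu(u)+a\qquad\text{for all }r\ge1.
\end{equation}
Average these translates over large squares and pass to a limit. Entropy is affine and upper semicontinuous, so we obtain a $\Z^2$-invariant measure $\nu$ that satisfies \eqref{eq:slow} and the same entropy bound. By Theorem \ref{thm:EL}, $\nu=(1-\alpha)m+\alpha\nu'$ with $\nu'$ of zero entropy. The entropy bound gives $\eta\ge\alpha\rho\cdot u\ge\alpha\|u\|$. Letting $r\to\infty$ in \eqref{eq:slow} gives $a\le\alpha K\|u\|$. The claim follows.

As $D_A(0,nu)/n$ is bounded, the claim implies that
\[\int e^{\delta(D_A(0,z)-\mu(z))}\,dm\le e^{o(\|z\|)}\]
along the ray $z=nu$. Since $D_A$ and $\mu$ are Lipschitz, this extends to all $z\ge0$, and by symmetry to all $z$. Summing over $z$ gives \eqref{eq:count}. The same bound shows that the positive part of $D_A(0,z)-\mu(z)$ has integral $o(\|z\|)$. The whole function has non-negative integral, so the $L^1$ statement follows.
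\end{proof}

\section{Proof of Theorem \ref{thm:rigid}: normal forms along a random flat}\label{sec:rigid}

Let $\cL$ be a geodesic automatic structure over $S$. We may assume that it maps bijectively onto $\Gamma$, and we use Notation \ref{not:automaton}. Fix $z_0>0$ in $\R^2$ at which $\mu$ is differentiable, and let $\lambda$ be the gradient there, so that $0\le\lambda_i\le K$. Our goal is the inequality $\lambda\cdot\ell(g)\le|g|_S$.

A \emph{node} is a prefix of a word of $\cL$. It is determined by its state and its \emph{position}, the element it represents. Distances and functions on $\Lambda$ are applied to nodes through their positions. Let $\pi$ delete the last letter of a node. Nodes are geodesic and can be completed to words of $\cL$ by suffixes of bounded length. So, after enlarging $K$, the fellow traveller property gives
\begin{equation}\label{eq:ft}
\dist(\pi^tx,\pi^ty)\le K(\dist(x,y)+1)
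\end{equation}
whenever both sides are defined.

\subsection{The view from a random element}
The \emph{view} from $g\in\Lambda$ consists of the coset $\Gamma g$, the functions
\[H(x)=D(1,gx)-D(1,g),\qquad b(x)=d(gx)-d(g)\qquad(x\in\Lambda),\]
and the nodes, with their states and the map $\pi$, translated by $g^{-1}$. Within a view, $D$ and $x\mapsto\bar x$ are translated too; they depend only on the coset. On each ball there are finitely many possibilities for these data. Thus the views have compact closure, and we call the limit points views as well.

A \emph{sample} is a view together with a flat $A$ such that $A(0)=1$. The shift $\theta^z$ acts on samples by moving the base point to $A(z)$. The restrictions of $A$ to $\{z\ge0\}$ and $\{z\le0\}$ are the \emph{forward} and \emph{backward quadrants}.

Take a uniformly random flat $A$ with $A(0)=1$. By Proposition \ref{prop:count} there are $k_n\to\infty$, $k_n=o(n)$, such that $\E D_A(0,z)=\mu(z)+o(k_n)$ uniformly for $\|z\|\le2n\|z_0\|$. Choose a lattice point $z$ uniformly in $nz_0+[0,k_n]^2$, and take the view from $A(z)$ together with the recentred flat. Let $\Prob$ be a limit point of the laws of these samples. It is shift invariant.

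Under $\Prob$, the map $\pi$ is defined on all nodes, lowers $H$ by one, and satisfies \eqref{eq:ft}. If $y$ is a node and $w$ labels a path from its state, then there is a node $yw$ with $\pi^{|w|}(yw)=y$. Put
\[\psi=H-\lambda\cdot b .\]
This is a Lipschitz function on $\Lambda$ that vanishes at the base point.

\begin{lemma}\label{lem:sample}
The following hold under $\Prob$.
\begin{enumerate}
\item[{\rm (a)}] Each $b_i$ is a Busemann function on $T_i$, and $b(A(z))=z$. The view determines the backward quadrant. Given the view, the two rays of the forward quadrant are independent and uniform among the rays on which $b_i$ increases.
\item[{\rm (b)}] The point of $\Omega$ given by the coset and the flat has law $m$.
\item[{\rm (c)}] Almost surely $\psi(A(z))=o(\|z\|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds on each fixed ball before passing to the limit. The law in (b) is invariant and is at most $[\Lambda:\Gamma]\,m$, so it equals $m$ by Lemma \ref{lem:ergodic}.

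For (c) we use a standard fact: a random function $f$ on $\Z^2$ with bounded stationary increments satisfies
\begin{equation}\label{eq:slope}
f(z)=\lambda'\cdot z+o(\|z\|)\quad\text{almost surely,}
\end{equation}
where $\lambda'\cdot z$ is the conditional mean of $f(z)-f(0)$ given the invariant events. Indeed, Birkhoff's theorem gives a limit on each rational ray. The Lipschitz property makes these limits $\Z^2$-invariant and the convergence uniform in the direction.

Take $f(z)=H(A(z))$. Telescoping across the square, and using the choice of $k_n$ and the differentiability of the convex function $\mu$ at $z_0$, we get $\E\lambda'=\lambda$. Since $H(x)-H(y)\le D(x,y)$, part (b) and Proposition \ref{prop:count} give $\lambda'\cdot z\le\mu(z)$ for all $z$. But $\E\lambda'\cdot z_0=\mu(z_0)$. So $\lambda'$ is almost surely a subgradient of $\mu$ at $z_0$, and hence equals $\lambda$.
\end{proof}

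\subsection{Counting loops}

\begin{lemma}\label{lem:loops}
Let $\sigma$ be a state that occurs in the view with positive probability. Then for every $r$,
\[Z_r:=\sum_{w\in M_\sigma,\ |w|=r}\omega(w)\,e^{\delta(r-\lambda\cdot d(w))}\le1 .\]
The corresponding sums over all paths of length $r$ in the strongly connected component of $\sigma$ are bounded independently of $r$.
\end{lemma}
\begin{proof}
By the construction of $\Prob$ and Proposition \ref{prop:count}, for infinitely many $n$ there is a set $P_n$ of prefixes of words of $\cL$ that end at $\sigma$, whose total weight is bounded away from zero, and whose members $x$ satisfy $d(x)=nz_0+o(n)$ and $|x|\ge n\mu(z_0)-o(n)$.

Fix $\alpha>0$ and let $k=\lfloor\alpha n\rfloor$. The words $g=xw^{(1)}\cdots w^{(k)}$, with $x\in P_n$ and each $w^{(j)}\in M_\sigma$ of length $r$, are geodesic and represent distinct elements. Since $d$ is subadditive, $\omega(g)\ge\omega(x)\prod_j\omega(w^{(j)})$. Since $\mu$ is monotone and is differentiable at $z_0$,
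\[\mu(d(g))\le n\mu(z_0)+\sum_j\lambda\cdot d(w^{(j)})+\e(\alpha)\alpha n+o(n),\]
where $\e(\alpha)\to0$ as $\alpha\to0$. Now \eqref{eq:count} gives $Z_r^k\le e^{\delta\e(\alpha)\alpha n+o(n)}$. Thus $\log Z_r\le\delta\e(\alpha)$ for every $\alpha$, and $Z_r\le1$.

The last claim follows by completing each path to a loop at $\sigma$ with a prefix and a suffix of bounded length.
\end{proof}

\subsection{Leaves}
For $z\in\Z^2$, let $x_z$ be the node at $\overline{A(z)}$ whose state is accepting. The next lemma is the degree argument.

\begin{lemma}\label{lem:cover}
There is a constant $R\ge K$ such that, for every $t\ge0$, every vertex of the flat lies within distance $R$ of $\pi^tx_z$ for some $z$.
\end{lemma}
\begin{proof}
By \eqref{eq:ft}, the map $z\mapsto\pi^tx_z$ is Lipschitz with a constant independent of $t$. Geodesic interpolation extends it to a continuous map $f\colon\R^2\to Y$ under which unit squares have images of uniformly bounded diameter. Identify the flat with $\R^2$, and let $p\colon Y\to\R^2$ be the product of the nearest point retractions onto its two lines. The map $p\circ f$ is at bounded distance from the identity, so it is onto. The centre of a square of the flat is its own only preimage under $p$. Hence all these centres lie in the image of $f$.
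\end{proof}

Let $N$ be the set of nodes within distance $R$ of the flat. Every $x\in N$ lies within $2R$ of $A(b(x))$.

We use the mass transport principle (see \cite{BLPS}) in the following form. Consider pairs consisting of a sample and one of its nodes, up to shifts. Each pair has a unique representative in which the node satisfies $b=0$. Let $\nu$ be the product of $\Prob$ with counting measure on such nodes. Then $\nu(N)<\infty$. If $f$ is a measurable shift equivariant map from a set $E$ of nodes to nodes, the invariance of $\Prob$ gives
\begin{equation}\label{eq:mt}
\int\#f^{-1}(y)\,d\nu(y)=\nu(E).
\end{equation}
From now on we ignore null sets.

For $x\in N$, let $Tx=\pi^{\tau(x)}x$ be the first of $\pi x,\pi^2x,\dots$ that lies in $N$, if there is one. By \eqref{eq:mt}, $T$ has finite fibres. Let $N_\infty$ be the set of points of $N$ with infinitely many iterated preimages under $T$. Each point of $N_\infty$ has a preimage in $N_\infty$, and its image, if defined, is in $N_\infty$. So \eqref{eq:mt} shows that $T$ is a measure preserving bijection of $N_\infty$. Let $\bar\tau\in[1,\infty]$ be the Birkhoff mean of $\tau$, and let $N_1=\{y\in N_\infty:\bar\tau(y)<\infty\}$.

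\begin{definition}
A \emph{leaf} is a sequence of nodes $(y_t)_{t\in\Z}$, with $\pi y_{t+1}=y_t$, obtained by filling in a $T$-orbit in $N_1$.
\end{definition}

The tower of height $\tau$ over each invariant set $\{\bar\tau\le C\}$ has finite measure, so Birkhoff's theorem applies along leaves, with equal averages in the two directions. The leaf through $y\in N_1$ visits $N$ with density $1/\bar\tau(y)$. By Poincar\'e recurrence, all its states lie in one strongly connected component.

\begin{lemma}\label{lem:dense}
Every vertex of the flat lies within distance $R$ of a point of $N_1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cover}, some node $y$ within $R$ of the given vertex belongs to $\pi^t(N)$ for a set of $t$ of positive upper density. In particular $y\in N_\infty$.

For $y'\in N_\infty$, let $\beta(y')$ be the number of points of $N$ whose $T$-orbit first enters $N_\infty$ at $y'$. This function is integrable by \eqref{eq:mt}. Let $k(n)$ be the largest $k$ with $H(T^{-k}y)\le H(y)+n$. The number of $x\in N$ with $\pi^tx=y$ for some $t\le n$ is at most $\sum_{0\le k\le k(n)}\beta(T^{-k}y)$, which is $O(k(n))$ by Birkhoff's theorem. Hence $\limsup k(n)/n>0$, and $\bar\tau(y)<\infty$.
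\end{proof}

\begin{lemma}\label{lem:tails}
There are $c,C>0$ such that, for $f\in\{-b_1,-b_2,\psi\}$ and all $t,a\ge0$,
\[\nu\{x\in N_1:\ \pi^tx\in N,\ f(x)-f(\pi^tx)\ge a\}\le Ce^{-ca}.\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sample}(a), every node $x$ of the view satisfies
\begin{equation}\label{eq:hit}
\Prob(x\in N\mid\text{view})=O\big(e^{-\rho\cdot b(x)^+}\big),
\end{equation}
where positive parts are taken in each coordinate. For $f=-b_i$, normalize $b(x)=0$. There are boundedly many candidates for $x$, and \eqref{eq:hit} applied to $\pi^tx$ gives the result.

Let $f=\psi$. The map $x\mapsto y=\pi^tx$ is injective on the set in question, so we may measure its image and normalize $b(y)=0$. Fix a small $\eta>0$. By the first case we may discard the points with $b_i(x)\le-\eta a$ for some $i$. Write $x=yw$, where $w$ labels a path of length $t$ in the component of the state of $y$. Since $x,y\in N$,
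\[d_i(w)=|b_i(x)|+O(1)\le b_i(x)+2\eta a+O(1).\]
As $t-\lambda\cdot b(x)\ge a$, we get $t-\lambda\cdot d(w)\ge(1-4K\eta)a-O(1)$. Moreover the bound in \eqref{eq:hit} is $O(65^{2\eta a}\omega(w))$. Summing over $w$ with Lemma \ref{lem:loops}, we find that the measure is $O(65^{2\eta a}e^{-\delta(1-4K\eta)a})$. This suffices if $\eta$ is small.
\end{proof}

Say that $f$ is \emph{tight} on a leaf if the values $f(y_t)$ have the same limiting distribution for $t\to\infty$ and $t\to-\infty$, and this is a probability measure on $\R$. By Birkhoff's theorem, the distance to the flat is tight on every leaf.

\begin{proposition}\label{prop:tight}
There is a shift invariant vector $v\ge0$, $v\neq0$, determined by the view, such that $b(y_t)=tv+o(|t|)$ on every leaf. The function $\psi$ is tight on every leaf. If $v_i=0$, then so is $b_i$.
\end{proposition}
\begin{proof}
Birkhoff's theorem gives a vector $v$ for each leaf. By \eqref{eq:ft}, $v=-\lim b(\pi^tx)/t$ for every node $x$. So $v$ depends only on the view and is shift invariant. Lemma \ref{lem:sample}(c) gives $\psi(y_t)=o(|t|)$, so $\lambda\cdot v=1$ and $v\ne0$.

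Let $f$ be as in Lemma \ref{lem:tails}, and let $E\subseteq N_1$ be a $T$-invariant set on which $\bar\tau$ is b.ounded. Put $F_k(x)=f(x)-f(T^kx)$, and write $T^kx=\pi^{\tau_k(x)}x$. Both $\tau$ and $F_1$ are integrable on $E$. From $s\le e^s$ we get
\[\tfrac c2F_k^+\le2\log(1+\tau_k/n)+(1+\tau_k/n)^{-2}e^{cF_k^+/2}.\]
Sum over $1\le k\le n$ and integrate over $E$. The first term contributes at most $2n\int_E\tau\,d\nu$. In the second, group the terms by the value $t$ of $\tau_k$. By Lemma \ref{lem:tails} they contribute $O(\sum_t(1+t/n)^{-2})=O(n)$. Therefore
\begin{equation}\label{eq:bounded}
\frac1n\sum_{k=1}^n\int_EF_k^+\,d\nu=O(1).
\end{equation}
Since $\int_EF_k\,d\nu=k\int_EF_1\,d\nu$, this forces $\int_EF_1\,d\nu\le0$ for every such $E$. Taking $f=-b_i$ gives $v_i\ge0$.

Suppose now that $f=\psi$, or that $f=-b_i$ and $v_i=0$ on $E$. Then $F_k/k\to0$ and $\int_EF_k\,d\nu=0$. By \eqref{eq:bounded}, the functions $U_n=\frac1n\sum_{k=1}^nF_k$ are bounded in $L^1(E)$. They satisfy
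\[U_n-U_n\circ T=F_1-\tfrac1n(F_{n+1}-F_1)\longrightarrow F_1 .\]
Koml\'os's theorem \cite{Komlos} says that an $L^1$-bounded sequence has a subsequence whose Ces\`aro means converge almost everywhere to a finite function. This gives $U$ with $U-U\circ T=F_1$. Thus along each leaf $f$ is a constant plus a finite measurable function on the tower. Tightness follows from Birkhoff's theorem.
\end{proof}

For a real sequence $(a_t)_{t\ge0}$ define
\[\med_ta_t=\inf\{a : \{t: a_t\le a\}\text{ has upper density at least }1/2\}.\]
This is monotone, commutes with adding constants, and is unchanged by shifting the sequence. For a node $x$ put
\[\Psi(x)=\med_t\psi(\pi^tx).\]
Then $\Psi$ is determined by the view, and $\Psi\circ\pi=\Psi$. By \eqref{eq:ft} and Proposition \ref{prop:tight}, it is finite and $|\Psi(x)-\Psi(y)|=O(\dist(x,y)+1)$. On a leaf it can also be computed in the forward direction:
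\begin{equation}\label{eq:forward}
\Psi(y_0)=\med_t\psi(y_t).
\end{equation}
Finally, $\Psi(x_z)-\psi(A(z))$ is stationary with bounded increments, so its slope in \eqref{eq:slope} is zero. Hence
\begin{equation}\label{eq:Psi}
\Psi(x)=o(\dist(1,x))\qquad(x\in N).
\end{equation}

\subsection{The lower bound on word length}
An element that is too short would make $\Psi$ drop sharply from one leaf to a nearby leaf. We transport this drop far along the leaves, where it contradicts \eqref{eq:Psi}.

\begin{proposition}\label{prop:lower}
For every $g\in\Gamma$ we have $\lambda\cdot\ell(g)\le|g|_S$.
\end{proposition}
\begin{proof}
Suppose that $\e=\lambda\cdot\ell(g)-|g|_S>0$. Let $z_n=d(g^n)$, so that $n\ell(g)\le z_n\le nd(g)$. Let $\cS_n$ be the event that the coset of the view is $\Gamma$ and $A(z_n)=g^n$. On $\cS_n$,
\begin{equation}\label{eq:drop}
\psi(g^n)\le n|g|_S-\lambda\cdot z_n\le-\e n .
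\end{equation}
We need two facts about conditioning on $\cS_n$.

(i) \emph{If an event $\cE$ is determined by the view, or is invariant under $\theta^{(1,0)}$ or $\theta^{(0,1)}$, then $\Prob(\cE\mid\cS_n)=O(\Prob(\cE))$, uniformly in $\cE$ and $n$.}

By Lemma \ref{lem:sample}, $\Prob(\cS_n\mid\text{view})\le\omega(g^n)\le2[\Lambda:\Gamma]\Prob(\cS_n)$. This proves the first case. For the second, $\cS_n$ is pulled back from $\Omega$. By Lemma \ref{lem:ergodic}, the Birkhoff mean of its indicator under either shift is $O(\Prob(\cS_n))$, and we integrate this mean over $\cE$.

(ii) \emph{Let $\Xi$ depend only on the forward quadrant and on the part of the view in a fixed ball. Suppose that $\Xi<\infty$ almost surely on a shift invariant event $\cV$ determined by the view. Then}
\[\sup_n\Prob\big(\cV\cap\{\Xi\circ\theta^{z_n}>C\}\mid\cS_n\big)\to0\qquad\text{\emph{as} }C\to\infty.\]

By Lemma \ref{lem:sample}(a), there are finitely many possible laws for $\Xi$ given the view. Those that occur with positive probability on $\cV$ give no mass to $\infty$. The claim follows because the event $\theta^{z_n}\cS_n$ is a condition on the coset and the backward quadrant, and so is determined by the view.

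We show that each of the events $\{v>0\}$, $\{v_1=0\}$ and $\{v_2=0\}$ has conditional probability tending to zero given $\cS_n$. Since they cover the sample space, this is a contradiction.

\smallskip
\emph{Case 1: $v>0$.} Consider the pairs $(y,w)$ with the following properties: $y$ is a node within $R$ of the base point; $w$ labels an infinite path from its state; the points $yw_t$ converge in both trees to the ends of the forward quadrant; and they lie within $R$ of that quadrant for a set of $t$ of positive density $\Delta$. Let $\Xi$ be the supremum over these pairs of
\[\max\big\{1/\Delta,\ \med_t(t-\lambda\cdot d(yw_t))\big\}.\]
This depends only on the data allowed in (ii). When $v>0$, these pairs are exactly the forward halves of the leaves through nodes within $R$ of the base point. There are finitely many of them, and $b(yw_t)=d(yw_t)$ for large $t$. By \eqref{eq:forward}, the displayed median equals $\Psi(y)-H(y)$. So $\Xi<\infty$ and (ii) applies.

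Fix $C$, and suppose that $\cS_n$ holds, $v>0$ and $\Xi\circ\theta^{z_n}\le C$. By Lemma \ref{lem:dense} and \eqref{eq:drop}, there is $y\in N_1$ within $R$ of $g^n$ with
\[\Psi(y)\le-\e n+KR+C,\qquad\bar\tau(y)\le C.\]
By \eqref{eq:ft}, $\dist(\pi^ty,\pi^tx_0)\le Bn$ for all $t$, where $B$ is independent of $n$. For large $n$, therefore, the following event $\cE_n$ holds: $v>0$, and for a set of $t$ of upper density at least $1/C$ there is $x\in N$ with
\[\dist(x,\pi^tx_0)\le Bn,\qquad\Psi(x)\le-\e n/2 .\]
The event $\cE_n$ is determined by the view. Indeed, both coordinates of $b(\pi^tx_0)$ tend to $-\infty$, so for large $t$ the condition $x\in N$ involves only the backward quadrant. By (i) and (ii), it remains to show that $\Prob(\cE_n)\to0$.

Let $E_n$ be the set of leaf points $y'$ for which there are $n'\ge n$ and $x\in N$ with $\dist(x,y')\le2Bn'$ and $|\Psi(x)-\Psi(y')|\ge\e n'/4$. By \eqref{eq:Psi} these sets decrease to a null set. By Birkhoff's theorem, the density of visits to $E_n$ along each leaf tends to zero. Choose $y_0\in N_1$ within $R$ of the base point. If $\cE_n$ holds and $n$ is large in terms of $\Psi(y_0)$, then \eqref{eq:ft} shows that $\pi^ty_0\in E_n$ for a set of $t$ of upper density at least $1/C$. So almost surely $\cE_n$ fails for all large $n$.

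\smallskip
\emph{Case 2: $v_1=0$.} The case $v_2=0$ is symmetric. Put
\[W(j)=\med_k\psi(A(j,k)),\qquad\Xi=\med_k\big(D_A(0,(0,k))-\lambda_2k\big).\]
We first check that $W$ is finite and $\Xi<\infty$ when $v_1=0$. Take a leaf $(y_t)$ and $\eta>0$. By Proposition \ref{prop:tight}, outside a set of times of upper density $\eta$, the numbers $b_1(y_t)$, $\psi(y_t)$ and the distance from $y_t$ to the flat are bounded. At these good times $t=\lambda_2b_2(y_t)+O(1)$. Hence $\psi(A(0,k))$ and $D_A(0,(0,k))-\lambda_2k$ are bounded on the set of $k$ within $K$ of $b_2(y_t)$ for some good $t\ge0$. The sequence $b_2(y_t)\sim v_2t$ has steps of size at most $K$. So the remaining $k\ge0$ have upper density at most $(2K+1)\eta/v_2$, which is less than $1/2$ for small $\eta$. This proves the assertion.

Let $\chi=-W(0)$, a finite function of the sample on $\{v_1=0\}$. Then
\[\psi(A(j,k))=W(j)+\chi\circ\theta^{(j,k)}.\]
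By Birkhoff's theorem, $W(0)=\med_k\psi(A(0,-k))$, so $W(0)$ is determined by the view. The difference $W(j)-W(0)$ is invariant under $\theta^{(0,1)}$. By Lemma \ref{lem:sample}(c), it is $o(j)$ in probability. Applying (i) to these two quantities gives
\[\Prob\big(v_1=0,\ W(d_1(g^n))\le-\e n/2\ \big|\ \cS_n\big)\to0 .\]
On the other hand, $H(x)-H(y)\le D(x,y)$ and \eqref{eq:drop} give
\[W(d_1(g^n))\le-\e n+\Xi\circ\theta^{z_n}\quad\text{on }\cS_n.\]
By (ii), $\Prob(v_1=0\mid\cS_n)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Points of differentiability of $\mu$ are dense. So on the positive quadrant $\mu$ is the supremum of the linear forms $\lambda$ considered above, and Proposition \ref{prop:lower} gives $\mu(\ell(g))\le|g|_S$.

Let $z\ge0$ be an integer vector. By Proposition \ref{prop:count}, at least $\frac12e^{n\rho\cdot z}$ elements $x\in\Lambda$ with $d(x)=nz$ satisfy $|\bar x|_S\le n\mu(z)+o(n)$. Hence $\rho\cdot z\le\grate\,\mu(z)$. Take $z=\ell(g)$.
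\end{proof}

\section{Loops of maximal growth and the proof of Theorem \ref{thm:obstruct}}\label{sec:obstruct}

Assume that a regular language of geodesics maps bijectively onto $\Gamma$ and that \eqref{eq:main} holds. We will reach a contradiction. Choose a state whose monoid of loops $M$ has growth rate $\grate$, meaning that $\limsup\frac1n\log\#\{w\in M : |w|=n\}=\grate$. Note that $\grate>0$.

In a finite strongly connected graph, the paths that omit a given path have smaller growth rate than all paths \cite[Corollary 4.4.9]{LindMarcus}. For small $\e>0$, the same holds for the paths of length $n$ with at most $\e n$ disjoint occurrences of the given path, as one sees by cutting at those occurrences.

\begin{lemma}\label{lem:straight}
There is a rational vector $v\ge0$ with $\rho\cdot v=\grate$ such that $\ell(w)=|w|v$ for every $w\in M$. Every subword $w$ of a word in $M$ satisfies $d(w)=|w|v+O(1)$.
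\end{lemma}
\begin{proof}
For a word $w$ let $\varphi(w)=\grate|w|-\rho\cdot d(w)$. This function is superadditive. By \eqref{eq:main} and Lemma \ref{lem:connect}(b), $\varphi\ge-C$ for some $C\ge0$.

Suppose that $\varphi(w')\ge C+1$ for some $w'\in M$. A word with $k$ disjoint occurrences of $w'$ then has $\varphi\ge k(C+1)-(k+1)C=k-C$. So the loops of length $n$ with more than $\e n$ disjoint occurrences represent distinct elements with $\rho\cdot d\le(\grate-\e)n+C$. They have growth rate at most $\grate-\e$. For small $\e$ the other loops also have growth rate less than $\grate$, which is impossible.

Thus $\varphi$ is bounded on $M$. Applying this to powers gives $\rho\cdot\ell(w)=\grate|w|$ for $w\in M$. Since $\log5$ and $\log13$ are linearly independent over $\Q$, the vector $v=\ell(w)/|w|$ is the same for all non-empty $w\in M$. Now $d(w)-\ell(w)\ge0$ has bounded scalar product with $\rho$, so it is bounded. The claim for subwords follows by completing them to loops.
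\end{proof}

\subsection{Loops that translate in both trees}
Suppose that $v>0$. Choose $k$ so that $kv\in\Z^2$ and
\[u=(1+2\qi)^{kv_1}(3+2\qi)^{kv_2}\in\Gamma .\]
No power of this Gaussian integer is divisible by $5$ or $13$, so $d(u^n)=nkv$ for $n\ge0$. Let $\gamma_0=1+2\qj$.

\begin{lemma}\label{lem:tori}
There are $c_1,c_2\in\Lambda$ with $c_1c_2^{-1}\in\Gamma\gamma_0$, and $r\ge1$, such that $|c_i^{-1}u^rc_i|_S\le rk$ for $i=1,2$.
\end{lemma}
\begin{proof}
Let $n$ be large and put $s=u^n\gamma_0u^n=u^{2n}+2\Nm(u)^n\qj$. This quaternion is divisible by neither $5$ nor $13$, so the product is reduced. Choose a multiple $k'$ of $k$ with $k'v\ge d(s)+(1,1)$.

An element $g$ with $d(g)=tv+O(1)$ is a reduced product of blocks with $d=k'v$ and a bounded remainder. After the first block there are $e^{\grate k'}$ choices for each block. By Lemma \ref{lem:connect}(a), at least one of them has a reduced factorization beginning with $cs$, where $d(c)=(1,1)$. Elements with no such block therefore have growth rate less than $\grate$. By Lemma \ref{lem:straight}, some $w\in M$ has a reduced factorization $w=g'sg''$ with $d(g')=t_0v+(1,1)$ for an integer $t_0$.

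Lemma \ref{lem:straight}, applied to prefixes and suffixes, shows that $w_to_i$ is boundedly close to the point of $[o_i,wo_i]$ at distance $tv_i$ from $o_i$. Hence
\[w_{t_0+jk}=g'u^ja_j,\qquad w_{t_0+(n+j)k}=g'u^n\gamma_0u^ja'_j\qquad(0\le j\le n/2),\]
where $a_j$ and $a'_j$ lie in a finite set independent of $n$. For large $n$ some value $c_1$ of $a_j$ repeats. The subword between the two prefixes then represents $c_1^{-1}u^{r_1}c_1$ and has length $r_1k$, for some $r_1\ge1$. We obtain $c_2$ and $r_2$ from the $a'_j$ in the same way, and take $r=r_1r_2$. Since $\Gamma$ is normal and contains $u$, it contains $g'c_1$ and $g'\gamma_0c_2$. So $c_1c_2^{-1}\in\Gamma\gamma_0$.
\end{proof}

Put $\gamma=c_1c_2^{-1}$, and let $n$ be a large multiple of $r$. Translation length is a conjugacy invariant, so Lemma \ref{lem:tori} and \eqref{eq:main} give
\begin{equation}\label{eq:short}
\rho\cdot\ell(u^n\gamma u^{\pm n}\gamma^{-1})\le2nk\grate=2\log\Nm(u^n).
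\end{equation}
The pure quaternion $y=\gamma\qi\gamma^{-1}$ has norm one and coordinates in $\Z[1/65]$. Modulo $9$ it is congruent to $\gamma_0\qi\gamma_0^{-1}=(-3\qi-4\qk)/5$. So its $\qi$-coordinate $\xi$ is congruent to $3$, and in particular $0<|\xi|<1$. Choose the sign so that $0<1\pm\xi<1$. As $1\pm\xi\in\Z[1/65]$, this implies
\begin{equation}\label{eq:product}
\ord_5(1\pm\xi)\log5+\ord_{13}(1\pm\xi)\log13<0 .
\end{equation}

Write $u^n=\alpha+\beta\qi$. Its norm is divisible by $65$, and it is itself divisible by neither prime, so $\beta$ is prime to $65$. The element in \eqref{eq:short} is represented by $(\alpha+\beta\qi)(\alpha\pm\beta y)$. This has norm $\Nm(u^n)^2$ and real part
\[\alpha^2\mp\beta^2\xi=\Nm(u^n)-\beta^2(1\pm\xi).\]
For large $n$ the real part has the same valuations at $5$ and $13$ as $1\pm\xi$. By \eqref{eq:translation} and \eqref{eq:product}, the left side of \eqref{eq:short} exceeds $2\log\Nm(u^n)$. This excludes $v>0$.

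\subsection{Loops that translate in one tree}
Suppose that $v=(v_1,0)$, and put $p=5$. The case $v=(0,v_2)$ is the same, with the trees exchanged and $p=13$. By \eqref{eq:main}, every word $w$ satisfies
\begin{equation}\label{eq:onetree}
\ell_1(w)\le v_1|w|,\qquad\text{and equality implies }\ell_2(w)=0 .
\end{equation}

There is a point $o$ of the metric tree $T_1$ that every $s\in S$ moves by at most $v_1$; this is the standard Helly argument (cf.\ \cite{BF}). The points that $s$ moves by at most $v_1$ form the closed $\frac12(v_1-\ell_1(s))$-neighbourhood of its axis or fixed set. If these subtrees were disjoint for $s$ and $s'$, we would have $\ell_1(ss')>2v_1$. So they meet pairwise, and hence have a common point.

Define a directed graph $\cG$ whose vertices are the directions at $o$. There are at most $p+1$ of them. For each $s\in S$ that moves $o$ by exactly $v_1$, draw an edge labelled $s$ from every direction other than that of $so$ to the direction of $s^{-1}o$. A word $w$ labels a closed path in $\cG$ exactly when $\ell_1(w)=v_1|w|$. In that case the points $w_to$ lie in order on $[o,wo]$, at intervals of length $v_1$. In particular, there is a vertex $\kappa$ such that the set $M'$ of words of $M$ labelling closed paths at $\kappa$ has growth rate $\grate$.

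By \eqref{eq:onetree}, all labels of closed paths at $\kappa$ are elliptic in $T_2$. They form a monoid. As $\cG$ is finite, the group they generate is generated by finitely many of them. By \cite[I.6.5]{Serre}, this group lies in the stabilizer $\Gamma_c$ of a vertex $c$ of $T_2$. For each vertex $\kappa'$ in the strongly connected component of $\kappa$, choose a path from $\kappa'$ to $\kappa$, with label $a_{\kappa'}$. Then for $w\in M'$, every point $w_to$ lies in one of the at most $p+1$ orbits $\Gamma_c\,a_{\kappa'}^{-1}o$.

The group $\Gamma_c$ acts freely on $T_1$. The quotient $X$ is a connected $(p+1)$-regular graph with $[\Lambda_{o_2}:\Gamma_{o_2}]$ vertices. This index is even, by the parity condition in the definition of $\Gamma$. It is also divisible by $27$, because $(1+2\qi)^4=-7-24\qi$ and its analogues for $\qj$ and $\qk$ generate $(\Z/3\Z)^3$ modulo $9$ and scalars. For $p=13$ use $(3+2\qi)^2=5+12\qi$ instead. Thus $X$ has $n\ge54$ vertices.

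Delete from $X$ all edges whose closures meet the image of one of our $p+1$ orbits. At least $n(p+1)/2-(p+1)^2\ge n$ edges remain, so some cycle avoids all these orbits. For $w\in M'$, the geodesic $[o,wo]$ projects to a non-backtracking path in $X$ of length $v_1|w|$. This path determines $w$, and it never follows the cycle for length more than $v_1$. The transition graph for non-backtracking paths in $X$ is strongly connected and has growth rate $\log p$. Hence $M'$ has growth rate less than $v_1\log p=\grate$. This contradiction completes the proof of Theorem \ref{thm:obstruct}. \qed

\begin{remark}
The fellow traveller property is used only through \eqref{eq:ft}, but Section \ref{sec:rigid} depends on it. We do not know whether $\Gamma$ has, over some generating set, a regular language of geodesics that maps onto it, or a rational growth series.
\end{remark}

\end{document}
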